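\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\dt}{\frac{\partial}{\partial t}}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left< #1 \right>}
\newcommand{\del}{\partial}
\newcommand{\delb}{\overline{\partial}}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\N}{\nabla}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Maximal Existence of Pluriclosed Flow on Complex Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

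\begin{abstract}
Streets and Tian conjectured that a solution to pluriclosed flow stays smooth for as long as its Aeppli class stays positive. We prove this conjecture on every compact complex surface. In particular the flow exists for all time, with arbitrary initial data, on every minimal surface of Class VII. The proof rests on a contraction property of the flow which holds in all dimensions.
\end{abstract}


\maketitle

\section{Introduction}

Let $(M^{2n},J)$ be a compact connected complex manifold, and let $\omega_0$ be a \emph{pluriclosed} metric on $M$, that is, a Hermitian metric with $\del\delb\omega_0=0$. The \emph{pluriclosed flow} of Streets and Tian \cite{ST10} is the initial value problem
\begin{gather}\label{PCF}
\dt\omega=-P^{1,1},\qquad \omega(0)=\omega_0,
\end{gather}
where $P$ is the Ricci form of the Bismut connection. Our normalization is fixed in (\ref{coordflow}) below. Let $c_1$ denote the Aeppli class of the Chern-Ricci form $-\I\del\delb\log\det g$. A solution satisfies $[\omega(t)]=[\omega_0]-tc_1$ in Aeppli cohomology, so it cannot exist beyond the time
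\begin{align*}
\tau^*:=\sup\{t\geq0\ |\ [\omega_0]-tc_1\mbox{ contains a positive definite form}\}.
\end{align*}

In \cite{ST13} Streets and Tian gave two conditional regularity theorems. A solution extends past a finite time if $\sup_M|P^{1,1}|$ is integrable in time (\cite{ST13} Theorem 1.2), or if the torsion and a certain potential function both remain bounded (\cite{ST13} Theorem 1.3). They conjectured that the optimal statement needs no such hypothesis: the solution should always exist on $[0,\tau^*)$ (\cite{ST13} Conjecture 5.2), just as for K\"ahler-Ricci flow \cite{TZ}. Their main motivation was the case of Class VII surfaces, where this conjecture is the first step of a geometrization program \cite{S20}.

The conjecture has been verified on several kinds of background. These include manifolds with a Hermitian metric of nonpositive bisectional curvature \cite{S16}, Bismut-flat manifolds with initial data in the torsion class of the flat metric \cite{GJS}, minimal non-K\"ahler surfaces of nonnegative Kodaira dimension \cite{GJS}, Oeljeklaus-Toma manifolds \cite{SW}, and nilmanifolds together with certain solvmanifolds and torus bundles \cite{FSV}. Each of these results uses a background metric with special curvature. Very recently Streets \cite{S26} proved the conjecture on all manifolds which admit a K\"ahler metric, using the fact that the background can then be chosen without torsion. Our main theorem settles the conjecture in complex dimension two, with no assumption on the background.

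\begin{thm}\label{main}
Let $(M^4,J)$ be a compact complex surface and let $\omega_0$ be a pluriclosed metric on $M$. Then the solution to (\ref{PCF}) exists smoothly on $[0,\tau^*)$, and $\tau^*$ is its maximal existence time.
\end{thm}

\noindent The proof uses neither the classification of surfaces nor the existence of curves. For K\"ahler surfaces the statement is contained in \cite{S26}. On a non-K\"ahler surface the time $\tau^*$ can be computed as in (\cite{ST13} \S5), and the theorem takes the following form.

\begin{cor}\label{nonkahler}
Let $(M^4,J)$ be a compact complex surface with $b_1(M)$ odd, and let $\omega_0$ be a pluriclosed metric on $M$. If $M$ is minimal, the solution to (\ref{PCF}) exists on $[0,\infty)$. Otherwise its maximal existence time is
\begin{align*}
\frac{1}{2\pi}\inf\left\{\int_E\omega_0\ \Big|\ E\subset M\mbox{ is a smooth rational curve with }E\cdot E=-1\right\}.
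\end{align*}
\end{cor}

\noindent To our knowledge this is new for general Hopf surfaces, for all Class VII surfaces with $b_2>0$, and for all nonminimal non-K\"ahler surfaces.

The main new tool is valid in every dimension. For a $(1,0)$-form $\alpha$ set
\begin{align*}
D\alpha:=\I\left(\del\overline\alpha-\delb\alpha\right).
\end{align*}
The forms $D\alpha$ are exactly the real $(1,1)$-forms which are trivial in Aeppli cohomology. We show that pluriclosed flow does not expand variations within an Aeppli class, provided they are measured by their one-form potentials.

\begin{thm}\label{contraction}
Let $(M^{2n},J)$ be a compact complex manifold and let $\omega(t)$ solve pluriclosed flow on $[t_0,t_1]$. Suppose $k(t)$ solves the linearization of the flow along $\omega(t)$, with $k(t_0)=D\xi_0$. Then there are $(1,0)$-forms $\xi(t)$ such that $\xi(t_0)=\xi_0$, $k(t)=D\xi(t)$, and $\sup_M\brs{\xi(t)}_{g(t)}$ is nonincreasing in $t$.
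\end{thm}

Let us indicate how this leads to Theorem \ref{main}. It suffices to bound the potential function $\phi$ of \cite{ST13}. Following \cite{S16} we describe the solution by a function $f$ and a $(1,0)$-form $\beta$. On a K\"ahler background $\beta$ is bounded by the maximum principle, and this is the starting point of \cite{S26}. In general the equation for $\beta$ is forced by the torsion of the background. On a surface the forcing term can be controlled once one has a sufficiently strong integral lower bound for the volume form. To obtain this bound we use a continuity argument to find a singular solution which is a limit of smooth ones. Buchdahl's Nakai-Moishezon criterion \cite{B00} provides a barrier function for these smooth solutions, and Theorem \ref{contraction} transfers the barrier to the singular solution with a small error. We then find that $\beta$ grows at most like $(\sup\phi)^{3/4}$, and an estimate on holomorphic discs closes the argument.

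The paper is organized as follows. In section \ref{evolution} we record evolution equations and reduce the regularity problem to a bound for $\phi$. In section \ref{contractionsec} we prove Theorem \ref{contraction} and derive integral inequalities from it. Sections \ref{volumesec}, \ref{Lpsec} and \ref{potentialsec} contain the estimates on surfaces for the total volume, the volume form, and the potential function, respectively. Theorem \ref{main} and Corollary \ref{nonkahler} are proved in section \ref{existence}, and section \ref{conclusion} describes what remains open.

\section{Evolution equations}\label{evolution}

We write real $(1,1)$-forms as $\chi=\I\chi_{i\bar j}dz^i\wedge d\bar z^j$, and in particular $\omega=\I g_{i\bar j}dz^i\wedge d\bar z^j$. Given a Hermitian metric $g$, a real $(1,1)$-form $\chi$ and a $(1,0)$-form $\alpha$, set
\begin{gather*}
T_{pi\bar q}=\del_pg_{i\bar q}-\del_ig_{p\bar q},\qquad
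\Theta(\chi)_i=g^{p\bar q}\left(\del_p\chi_{i\bar q}-\del_i\chi_{p\bar q}\right),\qquad \theta=\Theta(\omega),\\
\dv\alpha=g^{p\bar q}\del_{\bar q}\alpha_p,\qquad \Delta=g^{p\bar q}\del_p\del_{\bar q},\qquad \Box=\dt-\Delta.
\end{gather*}
Norms and inner products are taken with respect to $g$ unless otherwise indicated. Note that
\begin{gather*}
(D\alpha)_{i\bar j}=\del_{\bar j}\alpha_i+\del_i\overline{\alpha_j},\qquad \tr_gD\alpha=2\re\dv\alpha,\qquad
\Theta(D\alpha)_i=g^{p\bar q}\del_{\bar q}\left(\del_p\alpha_i-\del_i\alpha_p\right),
\end{gather*}
and that $D\del w=2\I\del\delb\re w$ for a complex function $w$. From $\del_{\bar q}(g^{p\bar q}\det g)=-g^{p\bar q}\overline{\theta_q}\det g$ we get, for any real function $F$,
\begin{align}\label{parts}
\int_MF\dv\alpha\ \omega^n=-\int_M\IP{\alpha,\del F-F\theta}\omega^n.
\end{align}

In complex coordinates pluriclosed flow has the two equivalent expressions (\cite{ST10})
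\begin{align}\label{coordflow}
\dt g_{i\bar j}=\del_i\del_{\bar j}\log\det g+\del_{\bar j}\theta_i+\del_i\overline{\theta_j}=-S_{i\bar j}+Q_{i\bar j}.
\end{align}
Here $\Gamma_{pi}^r=g^{r\bar s}\del_pg_{i\bar s}$ are the coefficients of the Chern connection $\N$, and
\begin{align*}
S_{i\bar j}=-g^{p\bar q}g_{r\bar j}\del_{\bar q}\Gamma^r_{pi},\qquad Q_{i\bar j}=g^{p\bar q}g^{r\bar s}T_{ip\bar s}\overline{T_{jq\bar r}}.
\end{align*}
The last expression in (\ref{coordflow}) defines a strictly parabolic quasilinear system for Hermitian metrics, and this system preserves the pluriclosed condition. Throughout the paper we fix the pluriclosed metric $\omega_0$ and set
\begin{align*}
\Omega=\omega_0^n,\qquad \rho=-\I\del\delb\log\det g_0,\qquad \psi=\log\frac{\omega^n}{\Omega},\qquad \cA(g)=\theta+\tfrac12\del\psi.
\end{align*}
Then (\ref{coordflow}) gives
\begin{align}\label{flowA}
\dt\omega=-\rho+D\cA(g),\qquad \Box\psi=\brs{T}^2-\tr_g\rho,
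\end{align}
where $\brs{T}^2=\tr_gQ$. For a pluriclosed metric on a surface we will also use
\begin{align}\label{surfaceids}
\brs{T}^2=2\brs{\theta}^2,\qquad (\tr_g\chi)\,\omega^2=2\chi\wedge\omega,\qquad \int_M\Delta F\ \omega^2=0.
\end{align}

Along a solution define an operator on $(1,0)$-forms by
\begin{align*}
\LL\alpha=\dt\alpha-\Theta(D\alpha)-\del\dv\alpha.
\end{align*}
It satisfies $\LL\del w=\del\Box w$ for every complex function $w$. The next two lemmas are due to Streets (\cite{S16}, see also \cite{S26} \S2). We include the proofs since we need the exact form of the identities.

\begin{lemma}\label{bochner}
Let $(M^{2n},\omega(t),J)$ be a solution to pluriclosed flow, and let $\alpha(t)$ be a family of $(1,0)$-forms. At a point where $g_{i\bar j}=\delta_{ij}$ set $Z_{pr}=\sum_iT_{ip\bar r}\overline{\alpha_i}$. Then
\begin{align*}
\Box\brs{\alpha}^2=2\re\IP{\LL\alpha,\alpha}-\sum_{p,r}\brs{\N_p\alpha_r}^2-\sum_{p,r}\brs{\del_{\bar p}\alpha_r+\overline{Z_{pr}}}^2.
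\end{align*}
\end{lemma}

\begin{proof}
We sum over repeated indices. Since $\N_{\bar p}\N_p\alpha_i=\N_p\N_{\bar p}\alpha_i+S_{i\bar r}\alpha_r$, we have
\begin{align*}
\Delta\brs{\alpha}^2=&\ \sum\brs{\N_p\alpha_r}^2+\sum\brs{\del_{\bar p}\alpha_r}^2+2\re\IP{\N_p\N_{\bar p}\alpha,\alpha}+S_{i\bar r}\alpha_r\overline{\alpha_i},\\
\dt\brs{\alpha}^2=&\ 2\re\IP{\del_t\alpha,\alpha}+S_{i\bar r}\alpha_r\overline{\alpha_i}-\sum\brs{Z_{pr}}^2,
\end{align*}
where the second line uses (\ref{coordflow}). On the other hand
\begin{align*}
(\LL\alpha)_i=\del_t\alpha_i-g^{p\bar q}\del_p\del_{\bar q}\alpha_i-(\del_ig^{r\bar q})\del_{\bar q}\alpha_r
=\del_t\alpha_i-\N_p\N_{\bar p}\alpha_i+T_{ip\bar r}\del_{\bar p}\alpha_r.
\end{align*}
Hence
\begin{align*}
\Box\brs{\alpha}^2=2\re\IP{\LL\alpha,\alpha}-\sum\brs{\N_p\alpha_r}^2-\sum\left(\brs{\del_{\bar p}\alpha_r}^2+2\re\left(Z_{pr}\del_{\bar p}\alpha_r\right)+\brs{Z_{pr}}^2\right),
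\end{align*}
which is the claim.
\end{proof}

\begin{lemma}\label{reduction}
Let $(M^{2n},\omega(t),J)$ be a solution to pluriclosed flow on $[a,\sigma)$. Suppose $\chi_t$ is a family of real $(1,1)$-forms with $\dt\chi=-\rho+D\nu$ and $\omega(a)=\chi_a+D\beta_0$, where $\nu$ and $\beta_0$ are fixed $(1,0)$-forms. Then there are real functions $f(t)$ and $(1,0)$-forms $\beta(t)$ with $f(a)=0$ and $\beta(a)=\beta_0$ such that
\begin{gather*}
\omega=\chi+\I\del\delb f+D\beta,\qquad \LL\beta=\Theta(\chi)-\nu,\\
\Box f=\psi+\tr_g\chi-n,\qquad \dt f=\psi-2\re\dv\beta.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\alpha=\beta_0+\int_a^t(\cA(g)-\nu)$. By (\ref{flowA}) we have $\omega=\chi+D\alpha$. Thus $\theta=\Theta(\chi)+\Theta(D\alpha)$, and so
\begin{align*}
\LL\alpha=\Theta(\chi)-\nu+\del\left(\tfrac12\psi-\dv\alpha\right).
\end{align*}
Solve $\Box w=\frac12\psi-\dv\alpha$ with $w(a)=0$, and put $\beta=\alpha-\del w$ and $f=2\re w$. The first two equations are immediate. The third follows from $2\re\dv\alpha=n-\tr_g\chi$, and the fourth follows from the third and the trace of the first.
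\end{proof}

For a solution on $[a,\sigma)$ and a smooth function $F$ on $M\times[a,\sigma)$, let $\cI[F]$ denote the solution to $\Box w=F$ with $w(a)=0$. The operator $\cI$ is linear and preserves positivity, so it satisfies the Cauchy-Schwarz inequality pointwise. Up to a linear function of $t$, the potential function of \cite{ST13} is
\begin{align}\label{phidef}
\phi=\cI[\tr_gg_0]\geq0.
\end{align}
To see that $\phi$ alone governs regularity we recall the following facts.

\begin{thm}\label{courant}
\emph{(\cite{GJS} \S5, building on \cite{S16}, \cite{JS})} Let $(M^{2n},\omega(t),J)$ be a solution to pluriclosed flow on $[a,\sigma)$, with $M$ compact and $\sigma<\infty$. There is a time-independent holomorphic structure on $T^{1,0}\oplus\Lambda^{1,0}$, and there are $(2,0)$-forms $B(t)$, such that the Hermitian metrics $G(t)$ defined by
\begin{align*}
\brs{X+\alpha}^2_G=\brs{X}_g^2+\brs{\alpha+i_XB}_g^2
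\end{align*}
satisfy $G^{-1}\dt G=-g^{p\bar q}R^G_{p\bar q}$, where $R^G$ is the Chern curvature of $G$. If the metrics $G(t)$ are uniformly equivalent to $G(a)$, then the solution extends smoothly past time $\sigma$.
\end{thm}

\begin{prop}\label{criterion}
Let $(M^{2n},\omega(t),J)$ be as in Theorem \ref{courant}. There is a constant $C$ such that
\begin{align*}
e^{-C(1+\phi)}g_0\leq g\leq e^{C(1+\phi)}g_0\qquad\mbox{on }M\times[a,\sigma).
\end{align*}
If $\phi$ is bounded, then the solution extends smoothly past time $\sigma$.
\end{prop}

\begin{proof}
This is the Schwarz lemma argument of \cite{GJS}. View the identity as a holomorphic bundle map from the metric $G(t)$ to the metric $G(a)$, and let $\Lambda=\brs{\Id}^2=\tr_GG(a)$. In the Bochner formula the curvature of $G$ cancels against $\dt G$, which leaves
\begin{align*}
\Box\Lambda\leq-\brs{\N\Id}^2+C\Lambda\tr_gg_0.
\end{align*}
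Since $\brs{\del\Lambda}^2\leq\Lambda\brs{\N\Id}^2$, we get $\Box\log\Lambda\leq C\tr_gg_0$. Hence $\Lambda\leq2ne^{C\phi}$ by the maximum principle. As $\det G=\det G(a)$, we have $\Lambda^{-1}G(a)\leq G\leq\Lambda^{2n-1}G(a)$. Restricting to $\Lambda^{1,0}$ gives the first claim, and Theorem \ref{courant} gives the second.
\end{proof}

\section{Pluriclosed flow as a contraction}\label{contractionsec}

\begin{proof}[Proof of Theorem \ref{contraction}]
By (\ref{flowA}) the linearized flow is $\dt k=D\cA'(k)$, where
\begin{align*}
\cA'(k)_i=\Theta(k)_i+\tfrac12\del_i\tr_gk+g^{p\bar s}g^{r\bar q}T_{ip\bar q}k_{r\bar s}.
\end{align*}
Thus $\alpha=\xi_0+\int_{t_0}^t\cA'(k)$ satisfies $D\alpha=k$. We now choose a gauge. Let $w$ be the real function solving $\Box w=\im\dv\alpha$ with $w(t_0)=0$, and set $\xi=\alpha+\I\del w$. Then
\begin{align*}
D\xi=k,\qquad \re\dv\xi=\tfrac12\tr_gk,\qquad \im\dv\xi=\dt w.
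\end{align*}
Since $\dt\xi=\cA'(k)+\I\del\dt w$, at a point where $g_{i\bar j}=\delta_{ij}$ we obtain
\begin{align*}
(\LL\xi)_i=T_{ip\bar r}k_{r\bar p}=T_{ip\bar r}\left(\del_{\bar p}\xi_r+\overline{\del_{\bar r}\xi_p}\right).
\end{align*}
Insert this into Lemma \ref{bochner}, with $Z_{pr}=\sum_i T_{ip\bar r}\overline{\xi_i}$. The first summand cancels the cross term of the square in that lemma, and the second completes a different square. The result is
\begin{align*}
\Box\brs{\xi}^2=-\sum_{p,r}\brs{\N_p\xi_r}^2-\sum_{p,r}\brs{\del_{\bar r}\xi_p-Z_{pr}}^2\leq0.
\end{align*}
The theorem follows from the maximum principle.
\end{proof}

We apply this to a family which joins a solution to a fixed background. For the rest of the paper fix $0<\tau<\tau^*$. The positive Aeppli classes form a convex set, so there is a $(1,0)$-form $\mu$ with $\omega_0-\tau\rho+\tau D\mu>0$. Then
\begin{align*}
\hat\omega_t:=\omega_0-t\rho+tD\mu,\qquad 0\leq t\leq\tau,
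\end{align*}
is a smooth family of pluriclosed metrics, uniformly equivalent to $\omega_0$. For $s\in[0,\tau]$ let $\omega^s(t)$ be the solution to pluriclosed flow with
\begin{align*}
\omega^s(s)=\hat\omega_s,
\end{align*}
and let $[s,\sigma(s))$ be its maximal interval of existence. Thus $\omega^0$ is the solution to (\ref{PCF}), and $\omega^s(t)$ lies in the Aeppli class of $\hat\omega_t$ for $t\leq\tau$. By the standard theory of strictly parabolic systems on compact manifolds, $\sigma(s)$ is lower semicontinuous and $\omega^s(t)$ depends smoothly on $(s,t)$ for $s\leq t<\sigma(s)$.

\begin{prop}\label{comparison}
There is a constant $K$, depending only on $\omega_0$, $\mu$ and $\tau$, with the following property. Suppose $0\leq s_1\leq s_2\leq t\leq\tau$, and $\sigma(s)>t$ for all $s\in[s_1,s_2]$.
\begin{enumerate}
\item Let $h$ be any Hermitian metric on $M$, let $F>0$ be smooth, and set $N(s)^2=\int_MF\tr_hg^s(t)\,\omega_h^n$ with $N\geq 0$. Then
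\begin{align*}
\brs{N(s_2)-N(s_1)}\leq K(s_2-s_1)\left(\int_M\brs{\del\log F-\theta_h}_h^2F\,\omega_h^n\right)^{\frac12}.
\end{align*}
\item Let $\mathbb D\subset M$ be an embedded holomorphic disc with coordinate $\zeta=x+\I y$, and write $\omega^s(t)|_{\mathbb D}=\I\,\ell_s\,d\zeta\wedge d\bar\zeta$. Let $\eta$ be a real Lipschitz function with compact support in $\mathbb D$, and set $N(s)^2=\int_{\mathbb D}\eta^2\ell_s\,dx\,dy$ with $N\geq 0$. Then
\begin{align*}
\brs{N(s_2)-N(s_1)}\leq K(s_2-s_1)\left(\int_{\mathbb D}\left(\eta_x^2+\eta_y^2\right)dx\,dy\right)^{\frac12}.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
The form $k=\frac{\del}{\del s}\omega^s$ solves the linearized flow along $\omega^s$. Differentiating $\omega^s(s)=\hat\omega_s$ and using (\ref{flowA}) gives $k(s)=D(\mu-\cA(\hat g_s))$. Let $K=\sup_{M\times[0,\tau]}\brs{\mu-\cA(\hat g_s)}_{\hat g_s}$. By Theorem \ref{contraction}, for each $s\in[s_1,s_2]$ there is a $(1,0)$-form $\xi$ with
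\begin{align*}
\frac{\del}{\del s}\omega^s(t)=D\xi,\qquad \I\,\xi\wedge\overline\xi\leq K^2\omega^s(t).
\end{align*}
In case (1) we have $\brs{\xi}^2_h\leq K^2\tr_hg^s(t)$, so (\ref{parts}) for the metric $h$ yields
\begin{align*}
\brs{\frac{d}{ds}N^2}=2\brs{\re\int_M\IP{\xi,\del\log F-\theta_h}_hF\,\omega_h^n}\leq2KN\left(\int_M\brs{\del\log F-\theta_h}_h^2F\,\omega_h^n\right)^{\frac12}.
\end{align*}
In case (2) write $\xi|_{\mathbb D}=\xi_\zeta d\zeta$. Then $\frac{\del}{\del s}\ell_s=2\re\del_{\bar\zeta}\xi_\zeta$ and $\brs{\xi_\zeta}^2\leq K^2\ell_s$, so
\begin{align*}
\brs{\frac{d}{ds}N^2}\leq4\int_{\mathbb D}\brs{\eta}|\del_{\bar\zeta}\eta|\brs{\xi_\zeta}dx\,dy\leq2KN\left(\int_{\mathbb D}\left(\eta_x^2+\eta_y^2\right)dx\,dy\right)^{\frac12}.
\end{align*}
Integrating in $s$ proves both inequalities.
\end{proof}

\section{Volume estimate}\label{volumesec}

From now on $n=2$. In this section we show that the total volume of the solutions $\omega^s$ cannot collapse before time $\tau$. We use repeatedly that $\int_M\chi\wedge D\alpha=0$ when $\chi$ is a closed $(1,1)$-form. The first lemma is classical.

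\begin{lemma}\label{gamma}
Let $(M^4,\omega_0,J)$ be a compact complex surface with pluriclosed metric and with $b_1(M)$ odd. There is a $(1,0)$-form $\gamma_0$ such that $\del\gamma_0=0$ and $\int_MD\gamma_0\wedge\omega_0=-1$. The form $D\gamma_0$ is $d$-exact.
\end{lemma}

\begin{proof}
If $\del\gamma=0$ then $D\gamma=\I\,d(\overline\gamma-\gamma)$, which gives the last claim. Suppose $\int_MD\gamma\wedge\omega_0=0$ for every $\del$-closed $\gamma$. Applying this to $\gamma$ and $\I\gamma$ gives $\int_M\dv_{g_0}\gamma\ \omega_0^2=0$. The operator $\Delta_{g_0}$ has index zero and its kernel consists of the constants, so by (\ref{surfaceids}) its image consists of the functions of mean zero. After adding a $\del$-exact form to $\gamma$ we may therefore assume $\dv_{g_0}\gamma=0$. Then $d\gamma=\delb\gamma$ is exact and anti-self-dual, so it vanishes. Thus every class in $H^{0,1}$ is represented by the conjugate of a holomorphic form, and $h^{0,1}\leq h^{1,0}$. But $h^{0,1}=h^{1,0}+1$ when $b_1$ is odd (\cite{BHPV} Theorem IV.2.7). This contradiction shows that the integral is nonzero for some $\gamma$, and we rescale.
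\end{proof}

\begin{prop}\label{volume}
There is a constant $v_0>0$ such that $\int_M\omega^s(t)^2\geq v_0$ whenever $0\leq s\leq t\leq\tau$ and $t<\sigma(s)$.
\end{prop}

\begin{proof}
Write $\omega=\omega^s(t)$ and $V(t)=\int_M\omega^2$. All constants in this proof are independent of $s$ and $t$. We claim there are $(1,0)$-forms $\gamma(t)$ with
\begin{align}\label{volclaim}
\brs{\gamma}\leq C,\qquad V-\int_MD\gamma\wedge\omega\geq c>0.
\end{align}

Suppose first that $b_1$ is odd. Take $\gamma_0$ from Lemma \ref{gamma}, solve $\Box w=\dv\gamma_0$ with $w(s)=0$, and set $\gamma=\gamma_0+\del w$. Then $\LL\gamma=0$, so $\brs{\gamma}\leq C$ by Lemma \ref{bochner}. Since $\omega$ is pluriclosed and $D\gamma_0$ is $d$-exact,
\begin{align*}
\int_MD\gamma\wedge\omega=\int_MD\gamma_0\wedge\omega=\int_MD\gamma_0\wedge(\omega_0-t\rho)=-1.
\end{align*}

If $b_1$ is even then $M$ is K\"ahler (\cite{B99}, \cite{Lamari}). By the $\del\delb$-lemma we can write $\omega_0=\kappa+D\alpha_0$ with $\kappa$ closed. Set $\chi_t=\kappa-t\rho$ and $\alpha_t=\alpha_0+t\mu$, so that $\hat\omega_t=\chi_t+D\alpha_t$. Apply Lemma \ref{reduction} with $\nu=0$ and $\beta_0=\alpha_s$, and let $\gamma$ be the resulting one-form. As $\chi_t$ is closed we again have $\LL\gamma=0$, and so $\brs{\gamma}\leq C$. Moreover
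\begin{align*}
V-\int_MD\gamma\wedge\omega=\int_M\chi_t\wedge\omega=\int_M\chi_t^2=\int_M\hat\omega_t^2-\int_M(D\alpha_t)^2\geq\int_M\hat\omega_t^2.
\end{align*}
The last step holds because the square of the exact form $\I\,d(\overline\alpha-\alpha)$ has integral zero, which gives $\int_M(D\alpha)^2=-2\int_M\del\alpha\wedge\overline{\del\alpha}\leq0$. This proves (\ref{volclaim}).

By (\ref{parts}) we have $\int_MD\gamma\wedge\omega=\re\int_M\IP{\gamma,\theta}\omega^2$. So (\ref{volclaim}) gives
\begin{align*}
c\leq V+CV^{\frac12}\left(\int_M\brs{\theta}^2\omega^2\right)^{\frac12}.
\end{align*}
Also, by (\ref{flowA}) and (\ref{surfaceids}),
\begin{align*}
\frac{dV}{dt}=2\int_M\brs{\theta}^2\omega^2-2\int_M\rho\wedge\hat\omega_t.
\end{align*}
Hence $\frac{dV}{dt}\geq c'V^{-1}-C$ whenever $V\leq\frac c2$, for some $c'>0$. Thus $V$ is increasing whenever it is below a fixed positive constant. The initial volumes $\int_M\hat\omega_s^2$ are bounded below, and the proposition follows.
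\end{proof}

\section{\texorpdfstring{$L^p$}{Lp} volume form estimate}\label{Lpsec}

In this section and the next we assume that $a\in[0,\tau)$ satisfies
\begin{align}\label{critical}
\sigma:=\sigma(a)\leq\tau,\qquad \sigma(s)>\tau\quad\mbox{for all }s\in(a,\tau].
\end{align}
We write $\omega=\omega^a$, and all undecorated quantities refer to this solution on $[a,\sigma)$. Apply Proposition \ref{comparison} (1) with $h=g_0$, $F=1$ and $s_2=t$. Since $\omega^t(t)=\hat\omega_t$, we get a constant $C_0$ such that
\begin{align}\label{mass}
\int_M\omega^s(t)\wedge\omega_0\leq C_0\qquad\mbox{whenever }a\leq s\leq t\leq\tau\mbox{ and }t<\sigma(s).
\end{align}
Our barrier comes from the following theorem.

\begin{thm}\label{buchdahl}
\emph{(Buchdahl \cite{B00})} Let $\omega'$ be a pluriclosed metric on a compact complex surface $M$, and let $\chi$ be a smooth real $(1,1)$-form with $\del\delb\chi=0$. Suppose that $\int_M\chi^2>0$, that $\int_M\chi\wedge\omega'>0$, and that $\int_Y\chi>0$ for every irreducible curve $Y$ with $Y\cdot Y<0$. Then $\chi+\I\del\delb u>0$ for some $u\in C^\infty(M)$.
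\end{thm}

\begin{lemma}\label{barrier}
Assume (\ref{critical}). There is a constant $c_0>0$ with the following property. For every $s\in(a,\sigma)$ there exist $u\in C^\infty(M)$ and $t_1\in(s,\sigma)$ such that
\begin{align*}
\omega^s(t)+\I\del\delb u\geq c_0\omega_0\qquad\mbox{for all }t\in[t_1,\sigma].
\end{align*}
\end{lemma}

\begin{proof}
Choose $c_0>0$ so that $4c_0C_0<v_0$ and $\hat\omega_\sigma>2c_0\omega_0$. By (\ref{critical}) the metric $\omega'=\omega^s(\sigma)$ is smooth. Set $\chi=\omega'-2c_0\omega_0$. By Proposition \ref{volume} and (\ref{mass}), both $\int_M\chi^2$ and $\int_M\chi\wedge\omega'$ are at least $v_0-4c_0C_0>0$. A form $D\alpha$ becomes exact when pulled back to a Riemann surface, so for any irreducible curve $Y$ we have
\begin{align*}
\int_Y\chi=\int_Y(\hat\omega_\sigma-2c_0\omega_0)>0.
\end{align*}
Theorem \ref{buchdahl} provides $u$ with $\omega^s(\sigma)+\I\del\delb u>2c_0\omega_0$. The lemma follows since $\omega^s(t)$ is continuous at $t=\sigma$.
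\end{proof}

We have no control over $u$ or $t_1$ as $s\rightarrow a$. The next proof needs only that $c_0$ is independent of $s$.

\begin{prop}\label{Lp}
Assume (\ref{critical}). For every $p>1$,
\begin{align*}
\sup_{a\leq t<\sigma}\int_Me^{-p\psi}\omega^2<\infty,\qquad \int_a^\sigma\int_Me^{-p\psi}\tr_gg_0\ \omega^2\,dt<\infty.
\end{align*}
\end{prop}

\begin{proof}
First choose $A>0$ so that $p\rho\leq(Ac_0-1)\omega_0$. Next choose $s\in(a,\sigma)$ so that $4AK^2(s-a)^2\leq1$. Finally take $u$ and $t_1$ from Lemma \ref{barrier}. For $t\in[t_1,\sigma)$ set
\begin{align*}
U=-p\psi+Au,\qquad W(t)=\int_Me^U\omega^2.
\end{align*}
Since $u$ does not depend on $t$, we have $\frac{dW}{dt}=(1-p)\int_Me^U\frac{\del\psi}{\del t}\,\omega^2$. By (\ref{flowA}) and (\ref{surfaceids}),
\begin{align*}
-p\frac{\del\psi}{\del t}=\Delta U-A\Delta u-2p\brs{\theta}^2+p\tr_g\rho,\qquad \int_Me^U\Delta U\,\omega^2=-\int_Me^U\brs{\del U}^2\omega^2.
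\end{align*}
Lemma \ref{barrier} gives $\Delta u\geq c_0\tr_gg_0-\tr_gg^s$. Therefore
\begin{align}\label{Wevol}
\frac{p}{p-1}\frac{dW}{dt}\leq\int_Me^U\left(-\brs{\del U}^2-2p\brs{\theta}^2-\tr_gg_0+A\tr_gg^s\right)\omega^2.
\end{align}
To estimate the last term, apply Proposition \ref{comparison} (1) with $h=g(t)$, $F=e^U$, $s_1=a$ and $s_2=s$. Here $N(a)^2=2W$, so
\begin{align*}
A\int_Me^U\tr_gg^s\,\omega^2\leq&\ 4AW+2AK^2(s-a)^2\int_Me^U\brs{\del U-\theta}^2\omega^2\\
\leq&\ 4AW+\int_Me^U\left(\brs{\del U}^2+\brs{\theta}^2\right)\omega^2.
\end{align*}
Inserting this into (\ref{Wevol}) yields
\begin{align*}
\frac{p}{p-1}\frac{dW}{dt}\leq4AW-\int_Me^U\tr_gg_0\ \omega^2.
\end{align*}
Hence $W$ is bounded on $[t_1,\sigma)$, and the last integral is integrable in time. The proposition follows because $u$ is bounded and the solution is smooth on $[a,t_1]$.
\end{proof}

\section{\texorpdfstring{$L^\infty$}{Uniform} potential estimate}\label{potentialsec}

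We continue to assume (\ref{critical}). Let $\phi$ be given by (\ref{phidef}), and let $(f,\beta)$ be given by Lemma \ref{reduction} with $\chi_t=\hat\omega_t$, $\nu=\mu$ and $\beta_0=0$. Fix $t'\in(a,\sigma)$ and set
\begin{align*}
\Phi=2+\sup_{M\times[a,t']}\phi,\qquad m=\sup_{M\times[a,t']}\brs{\beta}.
\end{align*}
All estimates in this section are on $M\times[a,t']$. The positive constants $c$ and $C$ may depend on the solution, but they are independent of $t'$.

By translating finitely many charts, we fix around every point of $M$ a closed holomorphic coordinate ball $\{\brs{z}\leq1\}$ centered at that point, on which $g_0$ is uniformly equivalent to the Euclidean metric. We will use the parabolic Alexandrov estimate of Krylov \cite{Krylov} and Tso \cite{Tso} in the following form. Let $\mathcal C$ be the product of the closed unit ball of $\mathbb R^4$ with a compact time interval. Suppose $w$ is smooth on $\mathcal C$ and $\del_tw-a^{kl}\del_k\del_lw\leq F$, where $(a^{kl})>0$ and $F\geq0$ are continuous. Then
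\begin{align}\label{ABP}
\sup_{\mathcal C}w\leq\sup_{\del_P\mathcal C}w^++C\left(\int_{\mathcal C}\frac{F^5}{\det(a^{kl})}\right)^{\frac15},
\end{align}
where $\del_P\mathcal C$ is the parabolic boundary and $C$ is an absolute constant.

\begin{lemma}\label{abplemma}
One has $\cI[e^{-2\psi}]\leq C\Phi$.
\end{lemma}

\begin{proof}
Choose $C_1$ so that $\Delta\brs{z}^2\leq C_1\tr_gg_0$ on each of our coordinate balls. For $\epsilon>0$ let $L$ be the maximum of $v=\epsilon\,\cI[e^{-2\psi}]-C_1\phi$ on $M\times[a,t']$, and consider the ball centered at a point where $L$ is attained. The function $w=v-\brs{z}^2$ has supremum $L$ and satisfies $\Box w\leq\epsilon e^{-2\psi}$. On the parabolic boundary it is at most $\max\{0,L-1\}$. The real coefficient matrix of $\Delta$ has determinant $4^{-4}(\det g)^{-2}\geq ce^{-2\psi}$. So (\ref{ABP}) gives
\begin{align*}
L\leq\max\{0,L-1\}+C\epsilon\left(\int_a^{\sigma}\int_Me^{-8\psi}\,\Omega\,dt\right)^{\frac15}.
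\end{align*}
Since $\Omega=e^{-\psi}\omega^2$, the integral is finite by Proposition \ref{Lp} with $p=9$. Fix $\epsilon$, independently of $t'$, so that the last term is at most $\frac12$. Then $L\leq\frac12$, and the lemma follows.
\end{proof}

\begin{lemma}\label{betalemma}
One has $m\leq C\Phi^{\frac34}$.
\end{lemma}

\begin{proof}
At a given point choose coordinates in which $g_0$ is the identity and $g^{-1}$ is diagonal with entries $\lambda_1,\lambda_2$. Then $\lambda_1\lambda_2=e^{-\psi}$ and $\lambda_1+\lambda_2=\tr_gg_0$. The torsion $\hat T$ of $\hat\omega$ is bounded and is skew in its first two indices, so
\begin{align*}
\Theta(\hat\omega)_1=\lambda_2\hat T_{21\bar2},\qquad \Theta(\hat\omega)_2=\lambda_1\hat T_{12\bar1},\qquad
\brs{\Theta(\hat\omega)}^2\leq C\lambda_1\lambda_2(\lambda_1+\lambda_2).
\end{align*}
Also $\brs{\mu}^2\leq C\tr_gg_0$. Thus
\begin{align}\label{forcing}
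\brs{\LL\beta}^2\leq C\left(1+e^{-\psi}\right)\tr_gg_0.
\end{align}
Lemma \ref{bochner} gives $\Box\brs{\beta}^2\leq2m\brs{\LL\beta}$. Since $\beta(a)=0$, the maximum principle and the Cauchy-Schwarz inequality yield
\begin{align*}
\brs{\beta}^2\leq Cm\,\cI\left[1+e^{-\psi}\right]^{\frac12}\phi^{\frac12}.
\end{align*}
Now $\cI[1]\leq\tau$, and $\cI[e^{-\psi}]\leq\cI[1]^{\frac12}\cI[e^{-2\psi}]^{\frac12}\leq C\Phi^{\frac12}$ by Lemma \ref{abplemma}. Hence $m^2\leq Cm\Phi^{\frac34}$.
\end{proof}

\begin{lemma}\label{meanlemma}
One has $f\geq c\phi-C$ and $\int_Mf\,\Omega\leq C(1+m)$.
\end{lemma}

\begin{proof}
Since $\psi\geq-2\log\tr_gg_0$ and $\hat g$ is uniformly equivalent to $g_0$, Lemma \ref{reduction} gives $\Box f\geq c\tr_gg_0-C$. The first claim follows from the maximum principle.

For the second, note that $\psi\leq\tr_{g_0}g$, so $\int_M\psi\,\Omega\leq C$ by (\ref{mass}). Moreover
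\begin{align*}
\int_a^\sigma\int_M\tr_gg_0\ \Omega\,dt\leq\int_a^\sigma\int_M\left(1+e^{-2\psi}\right)\tr_gg_0\ \omega^2\,dt<\infty
\end{align*}
by (\ref{mass}) and Proposition \ref{Lp}. The identity $\int_M\Delta e^{-\psi}\,\omega^2=0$ says that $\int_M\Delta\psi\,\Omega=\int_M\brs{\del\psi}^2\Omega$. Thus by (\ref{flowA}),
\begin{align*}
\frac{d}{dt}\int_M\psi\,\Omega=\int_M\left(\brs{\del\psi}^2+2\brs{\theta}^2-\tr_g\rho\right)\Omega.
\end{align*}
Integrating in time we find
\begin{align}\label{gradbound}
\int_a^\sigma\int_M\left(\brs{\del\psi}^2+\brs{\theta}^2\right)\Omega\,dt\leq C.
\end{align}
Finally, Lemma \ref{reduction} and (\ref{parts}) with $F=e^{-\psi}$ give
\begin{align*}
\frac{d}{dt}\int_Mf\,\Omega=\int_M\psi\,\Omega-2\re\int_M\IP{\beta,\del\psi+\theta}\Omega\leq C+2m\int_M\brs{\del\psi+\theta}\Omega.
\end{align*}
Integrate in time and use (\ref{gradbound}).
\end{proof}

It remains to bound $f$ above in terms of its average. On K\"ahler backgrounds Streets \cite{S26} uses a Lelong-Jensen type argument to prove an exponential integral bound of this kind, depending on $\sup\brs{\beta}$. We use Jensen's formula on individual discs, where Proposition \ref{comparison} leads to a pointwise bound with only a logarithmic loss.

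\begin{lemma}\label{disclemma}
One has $f\leq C(1+m)\log\Phi$.
\end{lemma}

\begin{proof}
Fix $t\in[a,t']$, a point $x_0\in M$, and a unit vector $v\in\mathbb C^2$. Consider the disc $\zeta\mapsto\zeta v$ in the coordinate ball centered at $x_0$. On this disc write $\omega=\I\,\ell\,d\zeta\wedge d\bar\zeta$ and $\beta=\beta_\zeta d\zeta$, so that $\brs{\beta_\zeta}\leq m\sqrt\ell$.

Given $0<r\leq e^{-1}$, let $\eta$ equal $1$ for $\brs{\zeta}\leq r$, equal $0$ for $\brs{\zeta}\geq\sqrt r$, and be affine in $\log\brs{\zeta}$ in between. Its Dirichlet integral is $4\pi/\log\frac1r$. Proposition \ref{comparison} (2), with $s_1=a$ and $s_2=t$, gives
\begin{align}\label{area}
\int_{\brs{\zeta}<r}\ell\,dx\,dy\leq Cr+\frac{C}{\log\frac1r}\leq\frac{C}{\log\frac1r}.
\end{align}
Let $r_j=\exp(-2^j)$ for $j\geq0$. By (\ref{area}) and the Cauchy-Schwarz inequality,
\begin{align*}
\int_{r_{j+1}<\brs{\zeta}<r_j}\frac{\sqrt\ell}{\brs{\zeta}}\,dx\,dy\leq\left(C2^{-j}\right)^{\frac12}\left(2\pi\,2^j\right)^{\frac12}\leq C.
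\end{align*}
By Proposition \ref{criterion} we have $\sqrt\ell\leq e^{C_2\Phi}$ for some $C_2\geq1$. Let $j_0$ be the least integer with $2^{j_0}\geq C_2\Phi$. Then $j_0\leq C\log\Phi$, and the integral of $\sqrt\ell/\brs{\zeta}$ over $\{\brs{\zeta}<r_{j_0}\}$ is at most $2\pi$. Summing over $j<j_0$ we obtain
\begin{align}\label{length}
\int_{\brs{\zeta}<\frac14}\frac{\sqrt\ell}{\brs{\zeta}}\,dx\,dy\leq C\log\Phi.
\end{align}

Since $\hat\omega+\I\del\delb f+D\beta>0$, on the disc we have $f_{\zeta\bar\zeta}\geq-C-2\re\del_{\bar\zeta}\beta_\zeta$. Let $\bar f(r)$ be the mean of $f$ over the circle $\brs{\zeta}=r$. Integrating over $\{\brs{\zeta}<r\}$ and applying Stokes theorem gives
\begin{align*}
\frac\pi2\,r\bar f'(r)\geq-Cr^2-m\int_{\brs{\zeta}=r}\sqrt\ell\,\brs{d\zeta}.
\end{align*}
Divide by $r$, integrate from $0$ to $R\in[\frac18,\frac14]$, and use (\ref{length}). This yields
\begin{align*}
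f(x_0)\leq\bar f(R)+C+Cm\log\Phi.
\end{align*}
Now average over the unit vectors $v$ and over $R\in[\frac18,\frac14]$. Since $f\geq-C$, the average of $\bar f(R)$ is at most $C\int_M(f+C)\,\Omega$. By Lemma \ref{meanlemma} this is at most $C(1+m)$, and the lemma follows because $\Phi\geq2$.
\end{proof}

\begin{prop}\label{phibound}
Assume (\ref{critical}). Then $\phi$ is bounded on $M\times[a,\sigma)$.
\end{prop}

\begin{proof}
Lemmas \ref{meanlemma}, \ref{disclemma} and \ref{betalemma} give in turn
\begin{align*}
\Phi\leq C+C\sup_{M\times[a,t']}f\leq C(1+m)\log\Phi\leq C\Phi^{\frac34}\log\Phi.
\end{align*}
Hence $\Phi$ is bounded independently of $t'$.
\end{proof}

\section{Existence Theorems}\label{existence}

\begin{proof}[Proof of Theorem \ref{main}]
The maximal existence time is $\sigma(0)$, and it is at most $\tau^*$ because $\omega(t)\in[\omega_0]-tc_1$. Fix $0<\tau<\tau^*$ and suppose $\sigma(0)\leq\tau$. Then the set $\{s\in[0,\tau]\ |\ \sigma(s)\leq\tau\}$ is nonempty. It is closed by lower semicontinuity, and it does not contain $\tau$ by short-time existence. Its largest element $a$ therefore satisfies (\ref{critical}). By Propositions \ref{phibound} and \ref{criterion}, the solution $\omega^a$ extends smoothly past $\sigma(a)$, which contradicts the definition of $\sigma(a)$. Thus $\sigma(0)>\tau$ for every $\tau<\tau^*$.
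\end{proof}

\begin{proof}[Proof of Corollary \ref{nonkahler}]
Let $\tau_1$ be the number in the statement, with $\tau_1=\infty$ if $M$ is minimal. By Theorem \ref{main} it suffices to show that $\tau^*=\tau_1$. For an irreducible curve $Y$ we have
\begin{align*}
\int_Y(\omega_0-t\rho)=\int_Y\omega_0+2\pi t\,K_M\cdot Y.
\end{align*}
If $Y$ is a smooth rational curve with $Y\cdot Y=-1$ then $K_M\cdot Y=-1$, and hence $\tau^*\leq\tau_1$. Every other irreducible curve with $Y\cdot Y<0$ has $K_M\cdot Y\geq0$ by the adjunction formula.

Now fix $0\leq t<\tau_1$. Take $\gamma_0$ from Lemma \ref{gamma}, and for $L>0$ set $\chi=\omega_0-t\rho-L\,D\gamma_0$. This form lies in $[\omega_0]-tc_1$ and has positive integral over every irreducible curve of negative self-intersection. Furthermore
\begin{align*}
\int_M\chi^2=\int_M(\omega_0-t\rho)^2+2L,\qquad \int_M\chi\wedge\omega_0=\int_M(\omega_0-t\rho)\wedge\omega_0+L,
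\end{align*}
and both are positive for large $L$. By Theorem \ref{buchdahl} the class of $\chi$ contains a positive definite form. Thus $\tau^*\geq\tau_1$.
\end{proof}

\section{Conclusion}\label{conclusion}

By Theorem \ref{main} and \cite{S26}, the existence conjecture of Streets and Tian holds on all compact complex surfaces and on all compact K\"ahler manifolds. We have not proved it for general non-K\"ahler manifolds of dimension $n\geq3$. The results of sections \ref{evolution} and \ref{contractionsec} are available there, but two later steps depend on the dimension in an essential way. The barrier of Lemma \ref{barrier} comes from Buchdahl's theorem and the volume estimate, and in higher dimensions one should expect to need control on subvarieties of intermediate dimension as well. Also, the forcing term $\Theta(\hat\omega)$ involves the product of the two largest eigenvalues of $g^{-1}$. This product is determined by the volume form, as in (\ref{forcing}), only when $n=2$.

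Finally, our estimates are not uniform as $t\rightarrow\infty$. In particular we do not prove the strong existence conjectures of \cite{ST13}, which ask for uniform curvature bounds and are used there to produce curves on Class VII surfaces. On minimal Class VII surfaces, Corollary \ref{nonkahler} turns those conjectures into questions about the long-time behavior of solutions which are now known to exist.

\end{document}
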